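\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dbar}{\overline{\partial}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Real analytic pseudoconvex boundaries in $\PP^n$]{Complex submanifolds of real analytic pseudoconvex boundaries in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Omega$ be a pseudoconvex domain with real analytic boundary in $\PP^n$. We show that, in contrast to the theorems of Diederich--Forn\ae ss and Kohn in $\CC^n$, the boundary can contain complex submanifolds of any prescribed dimension $q$ once $n$ is large. In our examples the $\dbar$--Neumann problem for $(0,q)$--forms is neither subelliptic nor compact. We also show that the $\dbar$--Neumann operators of $\Omega$ are all globally regular precisely when the boundary contains no complex curve.
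\end{abstract}

\maketitle

\section{Introduction}

A smoothly bounded domain $\Omega\subsetneq\PP^n$ is called pseudoconvex if the Levi form of its boundary is positive semidefinite. Such a domain is Stein (\cite{Takeuchi}). We consider domains whose boundary is real analytic, and we ask whether the boundary can contain a complex submanifold of positive dimension.

For bounded domains in $\CC^n$ it cannot, by the theorem of Diederich and Forn\ae ss \cite{DF78}. Together with Kohn's work \cite{Kohn79}, their theorem gives subelliptic estimates in all degrees. Most of the argument is local, but one step applies the maximum principle to $|z|^2$. Some such step is needed, since flat disc bundles have real analytic Levi flat boundaries in projective manifolds (\cite{DO85}). In $\PP^n$ itself, the published evidence points to a negative answer. For $n\ge3$ there are no real analytic Levi flat hypersurfaces (\cite{LinsNeto}). Bounded plurisubharmonic exhaustions exist (\cite{OS98}), and so do the $\dbar$--Neumann operators (\cite{BC00,CSW04}; see \cite{Shaw25} for a survey). Ohsawa and Sibony \cite{OS98} considered whether there is a strictly plurisubharmonic function near the boundary. For real analytic boundaries, Sibony showed that this is equivalent to the absence of complex curves (\cite{Sibony18}). He produced such a function when $n=2$ and the boundary has a strictly pseudoconvex point, and when $n\geq 3$ and $H^{2n-2}_{dR}(\Omega)\ne0$ (\cite{Sibony20}). In this paper we show that the answer is nevertheless positive, for submanifolds of every dimension.

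Our starting point is the principle behind the work of Straube and Zeytuncu \cite{SZ}, which has its origin in \cite{BS93}. Regularity is governed by the restriction of D'Angelo's form $\alpha$ to the null space of the Levi form, and errors in the remaining directions are absorbed by the Levi form. In \cite{SZ}, exactness of this restriction yields estimates. We use the principle to build a domain. We first construct a compact foliated CR submanifold $M\subset\PP^n$ with a closed, non-exact form along its leaves. We then thicken $M$ to a domain for which this form is $\alpha$. The result resembles the worm domain \cite{DF77}, with $M$ in place of the critical annulus. Since $M$ has no boundary, no flat cutoff function is needed, and the domain can be real analytic.

The main difficulty is that the leaves of $M$ accumulate on one another. Pseudoconvexity in the directions of accumulation requires certain weights to be plurisuperharmonic along the leaves. We obtain these weights from flat bundles of high dimensional spheres.

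Section \ref{results} contains the statements. The regularity criterion, Theorem \ref{criterion}, is proved in section \ref{criterion-proof}. In section \ref{thicken} we show when a foliated CR submanifold can be thickened (Proposition \ref{worm}). Section \ref{lorentz} supplies the weights, and section \ref{covers} the projective embedding (Proposition \ref{data}). Section \ref{cohomology} completes the proof of the main result, Theorem \ref{main}.

\section{Statement of results}\label{results}

We give $\PP^n$ and the line bundles $\OO(d)$ their Fubini--Study metrics, and write $\omega$ for the K\"ahler form. Let $\Omega\subsetneq\PP^n$ be smoothly bounded and pseudoconvex. Denote by $H^{p,j}(\overline\Omega)$ the $\dbar$--cohomology of the forms smooth on $\overline\Omega$, and by $H^{0,j}_b(b\Omega)$ the cohomology of the smooth tangential complex.

For $j\ge1$, the complex Laplacian on $(p,j)$--forms has a bounded inverse $N_{p,j}$ (\cite{BC00,CSW04}). We call $N_{p,j}$ \emph{globally regular} if it preserves smoothness up to the boundary. A subelliptic estimate implies a compactness estimate, and a compactness estimate implies global regularity (\cite{KN65}). If $N_{p,j}$ is globally regular, then $H^{p,j}(\overline\Omega)=0$, because $\dbar^*N_{p,j}f$ solves $\dbar u=f$ for closed $f$.

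Let $\rho$ be a defining function, and let $L_n$ be a field of type $(1,0)$ with $L_n\rho=1$ on $b\Omega$. The form $\alpha$ is real, and on vectors $L$ in the null space of the Levi form it is given by
\begin{equation}\label{alpha}
\alpha(\overline L)=\partial\dbar\rho(L_n,\overline L)\;.
\end{equation}
Replacing $\rho$ by $e^h\rho$ adds $dh$. Up to such a term, \eqref{alpha} is the form used in \cite{SZ}.

\begin{theorem}\label{main}
For every $q\ge1$ there is $n_0$ such that for all $n\ge n_0$, the space $\PP^n$ contains a pseudoconvex domain $\Omega$ with real analytic boundary and the following properties.

(i) The weakly pseudoconvex boundary points form a nonempty compact real analytic submanifold $M$, foliated by complex manifolds of dimension $q$. At each point of $M$, the null space of the Levi form is the tangent space of the leaf.

(ii) $H^{0,q}(\overline\Omega)$ and $H^{0,q}_b(b\Omega)$ are infinite dimensional.

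(iii) The $(0,1)$--part of $\alpha$ along the leaves is the restriction of a $\dbar$--closed real analytic form $f$, defined near $\overline\Omega$, for which $\dbar u=f$ has no solution continuous on $\overline\Omega$.
\end{theorem}

\begin{corollary}\label{cor}
For the domain in Theorem \ref{main}, there is no compactness estimate, and hence no subelliptic estimate, for $(0,q)$--forms. No neighborhood of $b\Omega$ carries a strictly plurisubharmonic function. In particular, $\overline\Omega$ has no Stein neighborhood.
\end{corollary}

The first statement follows from (ii). For the second, such a function would have a maximum on $M$, which is impossible on the leaf through that point.

Our next result says that for real analytic boundaries, complex curves are the only obstruction to regularity, and that a single equation detects them. By Theorem \ref{main}, the four conditions do not always hold.

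\begin{theorem}\label{criterion}
Let $\Omega\subsetneq\PP^n$ be pseudoconvex, with real analytic boundary. The following are equivalent.

(a) $b\Omega$ contains no germ of a complex curve.

(b) Subelliptic estimates hold for $(p,j)$--forms, for all $p$ and all $j\ge1$.

(c) All the operators $N_{p,j}$, $j\geq 1$, are globally regular.

(d) $\dbar\beta=\omega$ has a solution that is smooth on $\overline\Omega$.
\end{theorem}

\emph{Remark 1}: The form $\alpha$ is closed along any complex submanifold of the boundary (\cite{BS93}). It therefore makes the complex normal bundle of $b\Omega$ flat along that submanifold, with positive transition functions. This bundle is also a quotient of the ample bundle $T\PP^n$. So the leaves in Theorem \ref{main} cannot be compact, and $\alpha$ cannot be exact on $M$. The tension between flatness and ampleness dictates the hypotheses in section \ref{thicken}.

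\medskip
\emph{Remark 2}: In Theorem \ref{main}, the Levi form has at least $n-1-q$ positive eigenvalues everywhere. Thus condition $Z(j)$ holds for $j>q$, and $q$ is the highest degree in which subellipticity fails.

\medskip
\emph{Remark 3}: We do not estimate $n_0$, and the value that the proof gives is very large. We do not decide whether a real analytic pseudoconvex boundary in, say, $\PP^3$ can contain a curve.

\section{Proof of Theorem \ref{criterion}}\label{criterion-proof}

That (a) implies (b) is the local theorem of \cite{Kohn79} and \cite{DF78}. The implications from (b) to (c) and from (c) to (d) were explained in section \ref{results}.

Assume (d), and let $Z$ denote homogeneous coordinates. There is a $(1,0)$--form $\beta$, smooth on $\overline\Omega$, such that
\[
\partial\log|Z|^2-\beta=\sum_i s_i\,dZ_i
\]
is holomorphic on the cone over $\Omega$. The $s_i$ are homogeneous of degree $-1$. Evaluating on the Euler field gives $\sum s_iZ_i=1$. The functions $h_{ij}=s_iZ_j$ are therefore holomorphic on $\Omega$, smooth on $\overline\Omega$, and without common zeros there. Where $h_{ij}\neq0$, the quotients $h_{il}/h_{ij}=Z_l/Z_j$ are local coordinates. Hence $\sum|h_{ij}|^2$ is strictly plurisubharmonic on $\overline\Omega$, and a smooth extension is strictly plurisubharmonic nearby. By \cite{Sibony18}, Proposition 2.1 and Theorem 2.3, a compact real analytic pseudoconvex boundary that admits such a function contains no germ of a curve. This is (a). \qed

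\section{Prescribing $\alpha$ and pseudoconvexity}\label{thicken}

Let $X\subset\PP^n$ be a compact complex submanifold, with conormal bundle $N_X^*$, and let $M\subset X$ be compact and connected. A \emph{real atlas} for $(X,M)$ consists of finitely many holomorphic charts $(z,w)\in\CC^q\times\CC^\ell$ of $X$ that cover $M$, each with a holomorphic frame $e$ of $\OO(6)$, subject to the following conditions. In each chart, $M=\{\im w=0\}$. The variable $w$ is divided into blocks $w^a$. On an overlap, $\tilde w^a$ depends only on $w^a$, and $\tilde e=\lambda(w)e$ with $\lambda$ holomorphic. Finally, for real $w$,
\begin{equation}\label{atlas}
|d\tilde w^a|=\kappa_a|dw^a|\quad\text{with }\kappa_a>0\;,\qquad \lambda>0\;.
\end{equation}
Thus the transitions are conformal in each block, and $M$ is foliated by the complex manifolds $w=\text{const}$.

\begin{proposition}\label{worm}
Let $(X,M)$ have a real atlas, and assume the following.

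(A) $N_X^*\otimes\OO(3)$ is Griffiths positive.

(B) Some $F\in H^0(\PP^n,\OO(6))$ vanishes on $X$ and has $dF\neq0$ everywhere on $X$.

(C) For each block $a$ there are positive smooth functions $u_a$ on $M$, one in each chart, which satisfy $\tilde u_a=\lambda\kappa_a^2u_a$ and are strictly plurisuperharmonic in $z$.

Then every neighborhood of $M$ contains the closure of a pseudoconvex domain with real analytic boundary that has properties (i) and (iii) of Theorem \ref{main}.
\end{proposition}

Inequalities of the type in (C) also occur in the theory of the Diederich--Forn\ae ss index; see \cite{Yum}.

\begin{proof}
Extend each chart to a chart $(z,w,v)$ of $\PP^n$ with $X=\{v=0\}$, and extend $e$ holomorphically. By (B), we may take $\zeta:=F/e$ as the first component of $v$. Put $\psi=|e|$, $y=\im w$, and $\delta=|y|+|v|$. All estimates take place on compact subsets of the charts whose interiors cover $M$.

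For a $(1,0)$--vector $\tau=(\tau_z,\tau_w,\tau_v)$, write $\HH g$ for the complex Hessian of $g$ applied to $\tau$, and set
\[
Y=|y||\tau_z|+|\tau_w|\;,\qquad V=|v||\tau_z|+|\tau_v|\;,\qquad T=Y+V\;.
\]
Let $x_1,x_2,x_3$ be any of the pluriharmonic functions $y_j$, $\re v_j$, $\im v_j$, and let $g$ be smooth. Since $\delta|\tau|\lesssim T$, the product rule gives
\begin{equation}\label{errors}
|\HH(gx_1x_2)|\lesssim\|g\|_{C^2}T^2\;,\qquad |\HH(gx_1x_2x_3)|\lesssim\delta T^2\;.
\end{equation}
If $x_1$ is one of the $\re v_j$, $\im v_j$, then also $|\partial x_1(\tau)|\le V$ and $|x_1||\tau|\lesssim V+\delta T$, so that
\begin{equation}\label{errors2}
|\HH(gx_1x_2)|\lesssim VT+\delta T^2\;.
\end{equation}

We identify a neighborhood of $M$ with a disc bundle in its real normal bundle by the exponential map, which is real analytic. Quadratic forms on the normal bundle thereby become functions near $M$. We first construct a positive definite real analytic quadratic form $\Gamma$ such that
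\begin{equation}\label{Gamma}
\HH(\Gamma/\psi)\ge cT^2\quad\text{near }M\text{, in every chart.}
\end{equation}

Write $u_a=e^{-\Phi}$, and extend $\Phi$ independently of $y$ and $v$. By (C), $\HH_z\Phi>|\partial_z\Phi(\tau_z)|^2$ for $\tau_z\ne0$, where $\HH_z$ is the Hessian in $z$. Up to an error $O(\delta T^2)$, the quantity $e^{-\Phi}\HH(|y^a|^2e^\Phi)$ equals
\[
\tfrac12|\tau_{w^a}|^2+2\re\big(-i\,(y^a\cdot\tau_{w^a})\,\overline{\partial_z\Phi(\tau_z)}\big)+|y^a|^2\big(\HH_z\Phi+|\partial_z\Phi(\tau_z)|^2\big)\;.
\]
The middle term has modulus at most $\frac\theta2|\tau_{w^a}|^2+\frac2\theta|y^a|^2|\partial_z\Phi(\tau_z)|^2$. Taking $\theta<1$ close to $1$ and summing over $a$, we obtain
\begin{equation}\label{tangential}
\HH\Big(\sum_a|y^a|^2/u_a\Big)\ge cY^2-C\delta T^2\;.
\end{equation}
On $M$ we have $\tilde\psi=\lambda\psi$, and on $X$ we have $|\tilde y^a|^2=\kappa_a^2|y^a|^2+O(|y|^3)$. So the expressions $\psi\sum_a|y^a|^2/u_a$ define a positive definite quadratic form on the normal bundle of $M$ in $X$. Extend it by orthogonal projection to a form $\Gamma_0\geq0$ on the normal bundle of $M$ in $\PP^n$. Then $\Gamma_0/\psi$ differs from the function in \eqref{tangential} by cubic terms and by terms of the kind in \eqref{errors2}.

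By (A), $N_X\otimes\OO(-3)$ has a metric of Griffiths negative curvature. Choose a local square root $e^{1/2}$ of $e$ in $\OO(3)$, and let $h(z,w;v)$ be the squared norm of $v\otimes e^{-1/2}$. Negativity of the curvature gives $\HH h\ge cV^2$. On $M$, the product $\psi h$ does not depend on the chart. It defines a quadratic form $\Gamma_1\geq0$, and $\Gamma_1/\psi-h$ consists of cubic terms.

For $B>0$ the form $\Gamma_0+B\Gamma_1$ is positive definite, and
\[
\HH\big((\Gamma_0+B\Gamma_1)/\psi\big)\ge cY^2+cBV^2-CVT-C_B\,\delta T^2\;,
\]
with $c$ and $C$ independent of $B$. For $B$ large and $\delta$ small, this is \eqref{Gamma}. By the first estimate in \eqref{errors}, the inequality survives a $C^2$--small change of the coefficients of the form. We may therefore replace $\Gamma_0+B\Gamma_1$ by a real analytic form $\Gamma$.

Because $\lambda>0$, the local sections $\psi e^{-1}$ define a real analytic unit section $\sigma$ of $\OO(-6)$ on $M$. Extend $\sigma$ by parallel transport along normal geodesics. The function $\sigma F$ is real analytic near $M$, and in a chart it equals $\psi\zeta(1+g)$ with $g=0$ on $M$. For a large constant $A$, set
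\begin{equation}\label{rho}
\rho=A\Gamma-\re(\sigma F)\;,\qquad\Omega=\{\rho<0\}\;,
\end{equation}
inside a fixed tubular neighborhood on which \eqref{Gamma} holds. Since $\re\zeta$ is pluriharmonic, \eqref{errors} and \eqref{Gamma} give
\begin{equation}\label{levi}
\HH(\rho/\psi)\ge(cA-C)\,T^2\ge T^2\;.
\end{equation}

For $A$ large, $\rho$ is strictly convex on each normal disc. It vanishes at the center, has nonzero gradient there, and is positive where $\delta>C/A$. So $\Omega$ meets each normal disc in a nonempty, relatively compact, convex open set, and $d\rho\ne0$ on the boundary of that set. Hence $\Omega$ is a domain with real analytic boundary, $M\subset b\Omega$, and $\overline\Omega$ shrinks to $M$ as $A\to\infty$. For $\tau\ne0$, $T$ vanishes only at points of $M$ and only for $\tau$ tangent to a leaf. The Levi form vanishes on such vectors, since the leaves lie in $b\Omega$. Thus \eqref{levi} shows that $\Omega$ is pseudoconvex and satisfies (i).

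Let $L$ be tangent to a leaf. Then $L$ is in the kernel of the semidefinite Hessian of $\rho/\psi$, and \eqref{alpha} gives $\alpha(\overline L)=\overline L\log\psi$. The form $f=\dbar\sigma/\sigma$ is real analytic and $\dbar$--closed near $\overline\Omega$, and it restricts to $\dbar\log\psi$ on the leaves.

Suppose that $\dbar u=f$ with $u$ continuous on $\overline\Omega$. Then $e^{-u}\sigma$ is a holomorphic section of $\OO(-6)$ on $\Omega$ that is continuous and zero free on $\overline\Omega$. A small piece of a leaf, translated by $\zeta=s$ with $s>0$ small, lies in $\Omega$, because $\rho=-\psi s+O(s^2)$ there. So the section is holomorphic along the leaves. The logarithm of its norm is then continuous on $M$ and strictly plurisubharmonic on each leaf, which contradicts the maximum principle. This proves (iii).
\end{proof}

\section{Lorentz bundles and superharmonic weights}\label{lorentz}

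On a Riemann surface we write $\Delta u=d*du$, and $|\phi|^2=\phi\wedge*\phi$ for a real $1$--form $\phi$. Both are $2$--forms. A \emph{covering} will mean a nonconstant holomorphic map between compact connected Riemann surfaces. Branching is allowed, and pullbacks keep their names.

A \emph{Lorentz bundle} is a flat bundle with fiber $\mathbb R^{k,1}$ and structure group $SO_0(k,1)$. Its complexification $W$ is a holomorphic bundle of degree zero, and $W\cong W^*$. Let $\PP(W)$ be the bundle of lines in $W$, let $\OO_W(1)$ be the dual of the tautological bundle, and let $Q(W)\subset\PP(W)$ be the bundle of null lines. In a local flat Lorentz frame, the null vectors
\[
\nu(w)=\Big(\frac{1+w\cdot w}{2},\frac{1-w\cdot w}{2},w\Big)\;,\qquad w\in\CC^{k-1}\;,
\]
give a chart $(z,w)$ of $Q(W)$ and a frame $\nu$ of $\OO_W(-1)$. Such charts cover the bundle of real null lines, which is given by $\im w=0$ and has fiber $S^{k-1}$. On an overlap, $\tilde w$ depends only on $w$, and $\tilde\nu=\kappa(w)\nu$. For real $w$ we have $\kappa>0$ and $|d\tilde w|=\kappa|dw|$, because $\langle d\nu,d\nu\rangle=dw\cdot dw$.

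A function on the bundle of future pointing real null vectors has \emph{weight $b$} if it is homogeneous of degree $-b$. Its local expressions $u(\nu(w))$ satisfy $\tilde u=\kappa^{-b}u$. We apply $d$ and $\Delta$ along flat sections, that is, with $w$ fixed.

The first lemma provides a weight with a high power that is still superharmonic. Its proof uses the corrector method of homogenization theory (\cite{BLP}).

\begin{lemma}\label{sphere}
Let $b>0$ and $k>b+1$. Let $\Sigma_0$ be a compact Riemann surface of genus at least $k$, and $\mu$ a positive area form of mass one. There are a Lorentz bundle over $\Sigma_0$ with fiber $\mathbb R^{k,1}$ and semistable complexification $W_2$, a positive smooth function $R$ of weight one, and $c_0>0$, such that
\begin{equation}\label{R}
-\Delta\log R\ge b\,|d\log R|^2+c_0\mu\;.
\end{equation}
\end{lemma}

\begin{proof}
Write $\mathfrak{so}(k,1)=\mathfrak k\oplus\mathfrak p$, where $\mathfrak k=\mathfrak{so}(k)$ and $\mathfrak p\cong\mathbb R^k$. Choose closed real $1$--forms $\theta_1,\dots,\theta_k$ with disjoint supports and linearly independent cohomology classes. Put $\theta=\sum E_i\theta_i$ with $E_i\in\mathfrak p$. Then $d-t\theta$ is a flat connection on the trivial bundle for every real $t$.

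Let $\phi=\theta+dS$ be the harmonic part of $\theta$, where $S$ takes values in $\mathfrak p$. Choose the $E_i$ so that the $k$ components of $\phi$ are orthonormal in $L^2$. After the change of frame $e^{tS}$, flat sections satisfy
\[
d\nu=\big(t\phi+t^2\chi+O(t^3)\big)\nu\;,\qquad \chi=[S,\theta]+\tfrac12[S,dS]\;.
\]
The form $\chi$ takes values in $\mathfrak k$. Write a future pointing null vector as $\nu=\nu_0(1,x)$, with $|x|=1$. Since $\mathfrak k$ does not move $\nu_0$, along a flat section we have
\[
d\log\nu_0=t\,\phi\cdot x+O(t^3)\;,\qquad dx=t\big(\phi-(\phi\cdot x)x\big)+O(t^2)\;.
\]
The error terms are smooth in $(z,x,t)$, so they may be differentiated. As $d*\phi=0$, we get $\Delta\log\nu_0=t^2(|\phi|^2-|\phi\cdot x|^2)+O(t^3)$, where $|\phi|^2$ is summed over the components. Hence
\[
\nu_0^{\,b}\,\Delta\nu_0^{-b}=t^2\Xi+O(t^3)\;,\qquad \Xi=b(b+1)|\phi\cdot x|^2-b|\phi|^2\;.
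\]

For each fixed $x$, the integral of $\Xi$ over $\Sigma_0$ is $-\gamma$, where $\gamma=b(k-b-1)>0$. So there is a smooth function $g(z,x)$ whose Laplacian in $z$, with $x$ fixed, is $-\Xi-\gamma\mu$. Put $R^b=\nu_0^{-b}e^{t^2g}$. Because $dx$ and $d\log\nu_0$ are $O(t)$,
\[
R^{-b}\Delta R^b=-t^2\gamma\mu+O(t^3)\;.
\]
For small $t>0$, this gives \eqref{R}.

Finally, give $W_2$ the constant Hermitian metric of the trivial bundle. Its Chern curvature is $O(t)$. By the Chern--Weil formula, the degree of every holomorphic subbundle is at most $Ct$. Degrees are integers, so $W_2$ is semistable for small $t$.
\end{proof}

The second lemma provides a line bundle of positive degree on the base that can be traded for a bundle with positive transition functions, at arbitrarily small cost.

\begin{lemma}\label{circle}
Let $\Sigma_0$ have genus $g\ge2$, let $\mu$ be as above, and let $\eta>0$. On some covering $C$ of $\Sigma_0$ there are a Lorentz bundle $W_1$ with fiber $\mathbb R^{2,1}$, a line bundle $\KK$ of positive degree, and a positive smooth function $P$ of weight one, with the following properties.

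(1) $W_1\otimes\KK^2$ is ample.

(2) $\KK\cong\OO_{W_1}(1)$ holomorphically near the real points of $Q(W_1)$.

(3) $-\Delta\log P=|d\log P|^2=\mathsf A\le\eta\mu$, where $\mathsf A$ is a smooth form on $C$ of mass $2\pi\deg\KK$.
\end{lemma}

\begin{proof}
Let $0<\varepsilon<1$ be rational. By \cite{Heins} (see also \cite{Troyanov}), $\Sigma_0$ has a conformal metric of curvature $-1$ with a single cone point, of angle $2\pi(2g-1-\varepsilon)$. Its area form $\mathsf A=e^{2U}\mu$ has mass $2\pi\varepsilon$. The angle exceeds $2\pi$, so $\Delta U\ge-C_1\mu$ as distributions, with $C_1$ independent of $\varepsilon$. The Green function of $\Sigma_0$ then gives $\sup U\le\int U\mu+C_2$. By Jensen's inequality, $2\int U\mu\le\log(2\pi\varepsilon)$. Hence $\mathsf A\le\eta\mu$ for small $\varepsilon$.

Choose $C$ so that all ramification indices over the cone point are divisible by the denominator of $\varepsilon$. On $C$, all cone angles are multiples of $2\pi$. So the metric is the pullback of the Poincar\'e metric by a holomorphic map $D$ from the universal cover of $C$ to the upper half plane. This map is equivariant for a representation in $PSL(2,\mathbb R)\cong SO_0(2,1)$. Let $W_1$ be the associated bundle, and let $\KK\subset W_1$ be the null line bundle spanned by $\nu(D)$.

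We have $\langle\nu(w),\nu(w')\rangle=-\frac12(w-w')^2$. So $\KK$ has a metric in which $\nu(D)$ has norm $\im D$, and $2\pi\deg\KK=\int_C\mathsf A>0$. The filtration $\KK\subset\KK^\perp\subset W_1$ has quotients of degrees $\deg\KK$, $0$, and $-\deg\KK$. This gives (1). The pairing $\KK\otimes\OO_{W_1}(-1)\to\OO$ vanishes only where $w=D(z)$, which gives (2). For (3), take the Poisson kernel $P=\im D/|D-w|^2$.
\end{proof}

\section{Coverings and conormal bundles}\label{covers}

The bundle $\KK$ is very small compared with the canonical bundle of $C$. Yet (A) requires an embedding whose conormal bundle is controlled by a power of $\KK$ that does not depend on $\eta$. We obtain one by passing to further coverings.

We use the standard properties of nef and ample bundles on curves (\cite{Lazarsfeld}, chapter 6). In particular, a semistable bundle of nonnegative degree is nef. We also use that an ample bundle on a curve is Griffiths positive, and that an extension of Griffiths positive bundles on a compact manifold is Griffiths positive (\cite{Umemura}).

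A line bundle $\LL$ of positive degree becomes globally generated on a covering. To see this, choose two sections of some $\LL^l$ without common zeros, and adjoin their $l$--th roots.

\begin{lemma}\label{generate}
Let $W$ be a bundle of degree zero and rank $r\ge2$ on a compact Riemann surface $C$. Suppose that $\deg\KK>0$ and that $W^*\otimes\KK^2$ is ample. If $m_1\ge2r(r+1)$, then $W\otimes\KK^{m_1}$ is globally generated on some covering of $C$.
\end{lemma}

\begin{proof}
The bundle of lines in $\operatorname{Hom}(\CC^{r+1},W)$ has dimension $s=r(r+1)$. Let $H$ be the dual of its tautological bundle. Then $H\otimes\KK^2$ is ample, and $H^s=0$ because $\deg W=0$. The maps that are not surjective form a subvariety of codimension two. So $s-1$ general sections of a high power of $H\otimes\KK^2$ cut out a smooth connected curve $B$ that misses this subvariety. The curve $B$ covers $C$, and on it $W\otimes H$ is generated by $r+1$ sections. Moreover, $\deg_BH=2(s-1)\deg_B\KK$. Thus $\KK^{m_1}\otimes H^{-1}$ has positive degree on $B$, and is generated on a further covering.
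\end{proof}

\begin{lemma}\label{jacobian}
Let $\LL$ be a line bundle of positive degree on a compact Riemann surface $C$. There are a covering $\Sigma$ of $C$ and an embedding $\Sigma\subset\PP^{s}$ such that $\OO(1)|_\Sigma=\LL$ and $N_\Sigma^*\otimes\LL^2$ is nef.
\end{lemma}

\begin{proof}
Passing to a covering, we may assume that $C$ has genus $g\ge2$ and that $\LL$ is generated, so that $d=\deg\LL\ge2$. Embed $C$ in its Jacobian $J$. The conormal bundle $N^*_{C/J}$ is the kernel of $H^0(K_C)\otimes\OO\to K_C$. It has slope $-2$, and it is semistable by the theorem of Paranjape and Ramanan \cite{PR}. Hence $N^*_{C/J}\otimes\LL$ is nef.

The theta divisor $\Theta$ has degree $g$ on $C$, and restriction $\operatorname{Pic}^0J\to\operatorname{Pic}^0C$ is an isomorphism. So $\LL^g$ extends to a line bundle $\mathcal M$ on $J$ that is algebraically equivalent to $d\Theta$. Let $l$ be a large multiple of $g$, and let $[l]$ denote multiplication by $l$ on $J$. As $\operatorname{Pic}^0J$ is divisible, $[l]^*\mathcal M=\mathcal N^g$, where $\mathcal N$ is a translate of $\OO((l^2d/g)\Theta)$. For $l$ large, $\mathcal N$ embeds $J$ in some $\PP^{s'}$ as a scheme theoretic intersection of quadrics (\cite{Mumford}). Thus $N^*_J\otimes\mathcal N^2$ is generated.

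Let $C'$ be a component of $[l]^{-1}(C)$. Since $[l]$ is unramified, $C'$ is smooth, and its conormal bundle in $J$ is the pullback of $N^*_{C/J}$. On $C'$, the bundle $\LL\otimes\mathcal N^{-1}$ is torsion. Let $\Sigma\to C'$ be the associated unramified cyclic covering, on which $\LL\cong\mathcal N$.

Map $\Sigma$ to a projective space $\PP^s$ by the sections in $H^0(J,\mathcal N)\oplus H^0(C,\LL)$. The first summand gives an immersion $\Sigma\to C'\subset\PP^{s'}$. The second separates the points in a fiber of $\Sigma\to C'$: the bundle $\LL$ is generated, and the isomorphism $\LL\cong\mathcal N$ differs by distinct roots of unity at these points. So we have an embedding. The linear projection from $\PP^s$ to $\PP^{s'}$ shows that $N^*_\Sigma$ has a filtration with quotients $N_J^*$, $N^*_{C/J}$, and $\OO(-1)^{\oplus(s-s')}$. Each of these is nef after tensoring with $\LL^2$.
\end{proof}

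\begin{proposition}\label{data}
For every $q\ge1$ there is $n_0$ such that for all $n\geq n_0$, there is a pair $(X,M)$ in $\PP^n$, with leaves of dimension $q$, that satisfies the hypotheses of Proposition \ref{worm}.
\end{proposition}

\begin{proof}
Apply Lemma \ref{sphere} with $b=12q$ and $k=b+2$, to obtain $\Sigma_0$, $W_2$, $R$, and $c_0$. Put
\[
m_1=2(k+1)(k+2)\;,\qquad m_0=(k+1)m_1\;,\qquad m=m_0+2m_1+1\;.
\]
Apply Lemma \ref{circle} with $\eta=c_0/(72qm^2)$, to obtain $C$, $W_1$, $\KK$, and $P$. Since $W_2$ is nef, $W_2\otimes\KK^2$ is ample, and so is $W_1\otimes\KK^2$. Both $W_a$ are self dual. By Lemma \ref{generate}, we can pass to a covering on which both $W_a^*\otimes\KK^{m_1}$ are generated and $\deg\KK\ge2$. Then apply Lemma \ref{jacobian} to $\LL=\KK^{m_0}$, to obtain $\Sigma\subset\PP^{s_0}$. Set
\[
X_1=Q(W_1)\times_\Sigma Q(W_2)\;,
\]
and let $M_1\subset X_1$ be the set of real points. It is a bundle over $\Sigma$ with fiber $S^1\times S^{k-1}$. We take $X=X_1^q$ and $M=M_1^q$.

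\smallskip
\emph{The embedding, and conditions (A) and (B).} For $a=1,2$, choose an exact sequence
\[
0\to\mathcal R_a\to\OO^{\oplus(s_a+1)}\to W_a^*\otimes\KK^{m_1}\to0\;.
\]
It embeds $\PP(W_a)$ in $\Sigma\times\PP^{s_a}$, with $\OO_{\PP^{s_a}}(1)=\OO_{W_a}(1)\otimes\KK^{m_1}$. The bundle $\mathcal R_a^*$ is generated. Hence so is $\mathcal R_a\otimes\det\mathcal R_a^*$, which is an exterior power of $\mathcal R_a^*$. Since $\deg\mathcal R_a^*\le m_0\deg\KK$, the bundle $\mathcal R_a\otimes\LL$ is nef. The chain
\[
X_1\subset\PP(W_1)\times_\Sigma\PP(W_2)\subset\Sigma\times\PP^{s_1}\times\PP^{s_2}\subset\PP^{s_0}\times\PP^{s_1}\times\PP^{s_2}
\]
gives a filtration of the conormal bundle of $X_1$ with quotients
\begin{equation}\label{pieces}
N_\Sigma^*\;,\qquad\mathcal R_a\otimes\OO_{\PP^{s_a}}(-1)\;,\qquad\KK^{2m_1}\otimes\OO_{\PP^{s_a}}(-2)\qquad(a=1,2)\;.
\end{equation}
After tensoring with $\OO(3,3,3)$, each of these is the product of an ample bundle from $\Sigma$ and positive line bundles from $\PP^{s_1}$ and $\PP^{s_2}$. It is therefore Griffiths positive.

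Embed $(\PP^{s_0}\times\PP^{s_1}\times\PP^{s_2})^q$ in $\PP^{n_1}$ by the Segre map, and embed $\PP^{n_1}$ linearly in $\PP^n$, where $n\ge n_0:=n_1+\dim X+1$. The conormal bundle of $X$ in $\PP^n$ is filtered by copies of $\OO(-1)$, by the conormal bundle of the Segre variety, and by the bundles \eqref{pieces} from each of the $q$ factors. The Segre variety is cut out by quadrics. So all these bundles are Griffiths positive after tensoring with $\OO(3)$, and (A) follows.

For (B), choose linear forms $l_0,\dots,l_{\dim X}$ on $\PP^{n_1}$ without common zeros on $X$, and take $F=\sum_iZ_{n_1+1+i}\,l_i^5$.

\smallskip
\emph{The real atlas.} By Lemma \ref{circle}(2), near $M_1$ we have
\[
\OO(1,1,1)=\KK^{m_0+2m_1}\otimes\OO_{W_1}(1)\otimes\OO_{W_2}(1)\cong\OO_{W_1}(m)\otimes\OO_{W_2}(1)\;.
\]
On $X_1$, use the charts $(z,w^1,w^2)$ from section \ref{lorentz}, with the frames $\nu_1^{-6m}\otimes\nu_2^{-6}$ of $\OO(6,6,6)$, where $\nu_a=\nu(w^a)$. The frames have transition factor $\kappa_1^{-6m}\kappa_2^{-6}$. Products of these charts and frames form a real atlas for $(X,M)$, with $2q$ blocks.

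\smallskip
\emph{Condition (C).} Let $(b_1,b_2)$ be one of the pairs $(6m,6)$, $(6m-2,6)$, $(6m,4)$, and put $\varphi=-b_1\log P-b_2\log R$. By \eqref{R} and Lemma \ref{circle}(3),
\begin{align*}
\Delta\varphi&\ge12q\,b_2|d\log R|^2+4c_0\mu\;,\\
q|d\varphi|^2&\le2qb_1^2\mathsf A+2qb_2^2|d\log R|^2\le c_0\mu+12q\,b_2|d\log R|^2\;.
\end{align*}
So $\Delta\varphi-q|d\varphi|^2\ge3c_0\mu$.

The form $\mu$ vanishes at the finitely many ramification points of $\Sigma\to\Sigma_0$. Choose a smooth function $g$ on $\Sigma$ that equals $|z|^2$ in a coordinate centered at each of them. Replacing $\varphi$ by $\varphi+\varepsilon g$ changes $\Delta\varphi-q|d\varphi|^2$ by $\varepsilon(\Delta g+O(|dg|))$. This change is positive near the ramification points, and is dominated by $c_0\mu$ elsewhere when $\varepsilon$ is small. We thus obtain functions $\varphi_{b_1,b_2}$, with the transformation law of $\varphi$, that satisfy
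\begin{equation}\label{strong}
\partial_z\partial_{\bar z}\varphi_{b_1,b_2}>q\,|\partial_z\varphi_{b_1,b_2}|^2\quad\text{on }M_1\;.
\end{equation}

Now fix a block $a$, belonging to the $i$--th factor of $X$. Let $\Phi=\sum_{j=1}^q\varphi_j$, where $\varphi_j$ is a function on the $j$--th factor, chosen as follows. For $j\ne i$, take $\varphi_{6m,6}$. For $j=i$, take $\varphi_{6m-2,6}$ if the block is $w^1$, and $\varphi_{6m,4}$ if it is $w^2$. Then $u_a=e^{-\Phi}$ satisfies $\tilde u_a=\lambda\kappa_a^2u_a$. By \eqref{strong} and the Cauchy--Schwarz inequality, for $\tau\ne0$ tangent to a leaf,
\[
\HH_z\Phi>q\sum_j|\partial_{z_j}\varphi_j|^2|\tau_j|^2\ge|\partial_z\Phi(\tau)|^2\;.
\]
So $u_a$ is strictly plurisuperharmonic in $z$, and (C) holds.
\end{proof}

\section{Leaves and cohomology: Proof of Theorem \ref{main}}\label{cohomology}

Propositions \ref{worm} and \ref{data} give domains with properties (i) and (iii) in every neighborhood of $M$. We show that (ii) holds when the neighborhood is small. We keep the notation from the proof of Proposition \ref{data}. Denote by $H^j_{\mathcal F}(M)$ the $\dbar$--cohomology of the $(0,j)$--forms along the leaves that are smooth on $M$, and similarly for $M_1$.

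Fix a point $z_0\in\Sigma$ and a coordinate disc centered at it. Let $\chi(z)$ be a cutoff function in this disc that equals one near $z_0$. In a flat trivialization over the disc, choose a coordinate $t$ on the conic fiber of $Q(W_1)$ in which the real points are $|t|=1$. For a polynomial $r$ with $r(0)=0$, put
\[
\beta_r=r(t)\,\dbar\chi/z\;,
\]
extended by zero. These forms are smooth and $\dbar$--closed on a common neighborhood of $M_1$ in $X_1$.

\begin{lemma}\label{cousin}
If $r\ne0$, then the class of $\beta_r$ in $H^1_{\mathcal F}(M_1)$ is not zero.
\end{lemma}

\begin{proof}
Suppose that $\beta_r=\dbar u$ along the leaves, with $u\in C^\infty(M_1)$. Then $s=\chi r(t)/z-u$ is a smooth section of the pullback of $\OO_\Sigma(z_0)$ that is holomorphic along the leaves. Its residue over $z_0$ is $r(t)$. In each chart, the derivative $\partial s/\partial w^1$ with respect to the real variable $w^1$ is also holomorphic along the leaves.

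Since $\deg\KK\ge2$, we can give $\OO_\Sigma(z_0)$ a metric whose curvature form $\mathsf B$, of mass $2\pi$, satisfies $\mathsf A-\mathsf B>0$. The function $\Psi=|\partial s/\partial w^1|/P$ does not depend on the chart. Where it is positive, $\Delta\log\Psi=\mathsf A-\mathsf B>0$. So $\Psi$ has no positive maximum on $M_1$, and it vanishes identically. Thus $r$ is constant on the unit circle, and $r=0$.
\end{proof}

To pass to the product we use a harmonic current, in the sense of Garnett \cite{Garnett}. By the maximum principle, no real $u\in C^\infty(M_1)$ has $\Delta u>0$ everywhere. The Hahn--Banach theorem therefore gives a functional $\mathcal T$ on the continuous $2$--forms along the leaves of $M_1$ that annihilates all $\Delta u$ and is positive on positive forms. For a $(0,1)$--form $\gamma$ along the leaves, set $\Lambda(\gamma)=\mathcal T(\partial\gamma)$. Then $\Lambda(\dbar u)=0$ for all smooth $u$.

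As in section \ref{thicken}, let $\psi$ be the norm of the local frames of $\OO(6,6,6)$ on $X_1$. Let $\sigma_1$ be a smooth section of the dual bundle near $M_1$ that extends the unit section determined by these frames. The form $\gamma_0=\dbar\sigma_1/\sigma_1$ is $\dbar$--closed near $M_1$ in $X_1$, and it restricts to $\dbar\log\psi$ on the leaves. Since $\Delta\log\psi<0$, we have $\Lambda(\gamma_0)\ne0$.

Consider the $\dbar$--closed $(0,q)$--forms
\[
\Upsilon_r=\beta_r^{(1)}\wedge\gamma_0^{(2)}\wedge\dots\wedge\gamma_0^{(q)}
\]
near $M$ in $X$, where the superscripts indicate the factors. Suppose that $\Upsilon_r=\dbar u$ along the leaves of $M$, with $u$ smooth. Write $u=\sum_ju_j$, where $u_j$ omits $d\bar z_j$, and apply the distribution $\Lambda$ in each of the last $q-1$ factors. The terms $\dbar u_j$ with $j\ge2$ are annihilated. What remains says that $\Lambda(\gamma_0)^{q-1}\beta_r$ is $\dbar$ of a smooth function on $M_1$. By Lemma \ref{cousin}, $r=0$. So the $\Upsilon_r$ span an infinite dimensional subspace of $H^q_{\mathcal F}(M)$.

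Let $U=\{\operatorname{dist}(\cdot,M)^2<\varepsilon\}$, with $\varepsilon$ so small that all the $\Upsilon_r$ are defined on $U\cap X$. At points of $M$, the complex Hessian of $\operatorname{dist}(\cdot,M)^2$ is positive in the $n-q$ directions $(w,v)$. For small $\varepsilon$, the exhaustion $(\varepsilon-\operatorname{dist}^2)^{-1}$ of $U$ therefore has at least $n-q$ positive eigenvalues everywhere. By the theorem of Andreotti and Grauert \cite{AG}, $H^{q+1}(U,\mathcal S)=0$ for every coherent sheaf $\mathcal S$. Taking for $\mathcal S$ the ideal sheaf of $X$, we see that
\[
H^q(U,\OO)\to H^q(U\cap X,\OO)
\]
is onto. Hence the restriction map $H^q(U,\OO)\to H^q_{\mathcal F}(M)$ has infinite dimensional image.

Now choose $\Omega$ by Proposition \ref{worm}, with $\overline\Omega\subset U$. The leaves of $M$ are complex submanifolds of $b\Omega$, so the restriction map factors as
\[
H^q(U,\OO)\to H^{0,q}(\overline\Omega)\to H^{0,q}_b(b\Omega)\to H^q_{\mathcal F}(M)\;.
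\]
Both spaces in the middle are thus infinite dimensional. This is (ii), and Theorem \ref{main} is proved. \qed

\end{document}
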